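\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hh}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Yau's upper bound for nodal sets of Dirichlet eigenfunctions in planar Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, or more generally a domain bounded by finitely many chord-arc curves. We prove that the nodal set of a real Dirichlet eigenfunction with eigenvalue $\lambda$ has length at most $C(\Omega)\sqrt\lambda$. This is the order predicted by Yau's conjecture, and no smallness or convexity is assumed on the boundary. The proof adapts a scheme used for the planar Landis conjecture by Logunov, Malinnikova, Nadirashvili and Nazarov, and by Le Balc'h and Souza. The boundary is covered by cells of the size of the wavelength. In each cell, a positive multiplier and the Cauchy transform reduce the equation to a $\db$-equation. The cells are then absorbed by a Carleman weight, which we obtain from a boundary value problem for the complex eikonal equation.
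\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Nodal sets of Dirichlet eigenfunctions}

Let $\Omega\subset\R^n$ be a bounded domain and let $u\not\equiv0$ be a real-valued solution to
\begin{equation}\label{eq:eig}
-\Delta u=\lambda u\ \text{ in }\Omega,\qquad u\in H^1_0(\Omega).
\end{equation}
We write $Z_u=\{z\in\Omega\,;\,u(z)=0\}$. The version for domains of a conjecture of Yau \cite{Yau} asks whether
\begin{equation}\label{eq:yau}
\Hh^{n-1}(Z_u)\le C(\Omega)\sqrt\lambda .
\end{equation}

On closed manifolds, the upper bound and the matching lower bound were proved for analytic metrics by Donnelly and Fefferman \cite{DF88}. For smooth metrics, the lower bound is due to Br\"uning \cite{Bru} on surfaces and to Logunov \cite{Log} in general. The recent preprints \cite{OAI} prove the upper bound on smooth closed surfaces and disprove it in dimensions three and four.

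In a Euclidean domain the metric is analytic, and the difficulty lies at the boundary. The bound \eqref{eq:yau} was obtained in \cite{DF90} for analytic boundaries. Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN21} proved it for $C^1$ domains and for Lipschitz domains with a small local Lipschitz constant. Zhu and Zhuge extended it to quasiconvex Lipschitz domains \cite{ZZ23} and to polytopes \cite{ZZ24}. To our knowledge, the case of a general Lipschitz domain has remained open, even for $n=2$.

The works \cite{LMNN21,ZZ23,ZZ24} rest on monotonicity properties of the doubling index, which need the domain to be locally star-shaped, at least approximately. In the plane one can flatten the boundary conformally instead, but this replaces $\lambda$ by a rough potential. For real bounded potentials, the planar methods of \cite{LMNN25,LBS} lose a power of a logarithm, and such a loss really occurs \cite{KX}. Our aim is to use these methods along the boundary without any loss.

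\subsection{Main results}

A rectifiable Jordan curve is \emph{chord-arc} if the shorter arc between any two of its points has length at most a constant times their distance. A \emph{chord-arc domain} is a bounded domain whose boundary is a finite union of disjoint chord-arc curves. Every bounded Lipschitz domain of $\R^2$ is of this type.

\begin{theorem}\label{thm:nodal}
Let $\Omega\subset\R^2$ be a chord-arc domain. There exists $C=C(\Omega)$ such that every real-valued solution $u\not\equiv0$ to \eqref{eq:eig} satisfies
\[
\Hh^1(Z_u)\le C\sqrt\lambda .
\]
\end{theorem}

Br\"uning's lower bound is an interior estimate, so $\Hh^1(Z_u)$ is comparable to $\sqrt\lambda$ for large $\lambda$. Our second result is the corresponding quantitative unique continuation property.

\begin{theorem}\label{thm:tunnel}
Let $\Omega\subset\R^2$ be a chord-arc domain and let $B\subset\Omega$ be a disc. There exists $C=C(\Omega,B)$ such that every real-valued solution to \eqref{eq:eig} satisfies
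\[
\sup_\Omega|u|\le e^{C\sqrt\lambda}\sup_B|u| .
\]
\end{theorem}

For locally star-shaped Lipschitz domains, an estimate of this kind follows from \cite{AEWZ}.

\subsection{A local estimate at the boundary}\label{sec:local}

We identify $\R^2$ with $\C$. The physical variable is $z$ and the chart variable is $w=x+iy$. We write $B_r=B(0,r)$ and $B_r^+=B_r\cap\{y>0\}$.

Fix a distortion function $\eta$ and a constant $L$. A \emph{chart} is an $\eta$-quasisymmetric embedding $\Psi:B_8\to\C$, holomorphic in $B_8^+$, with $\Psi(0)=0$, $\diam\Psi(B_8)=1$ and
\begin{equation}\label{eq:ca}
\length\Psi(J)\le L\diam\Psi(J)\quad\text{for every interval }J\subset(-8,8).
\end{equation}
For $k>0$, a \emph{$k$-solution} is a real-valued solution $u\not\equiv0$ to
\[
\Delta u+k^2u=0\ \text{ in }\Psi(B_8^+)
\]
such that $U=u\circ\Psi$ is bounded, belongs to $H^1(B_8^+)$, and extends continuously by $0$ to $(-8,8)$. We always extend $U$ to $B_8$ as an odd function of $y$.

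Set $r(w,t)=\diam\Psi(B(w,t))$. If $x$ is real and $B(x,8t)\subset B_8$, then $(\Psi(x+t\,\cdot)-\Psi(x))/r(x,8t)$ is again a chart, in which $U(x+t\,\cdot)$ comes from a $k\,r(x,8t)$-solution. We call this \emph{rescaling}.

Charts arise as follows. Let $\Gamma$ be a boundary component of a chord-arc domain $\Omega$. Let $R$ map the unit disc conformally onto the component of $\widehat\C\setminus\Gamma$ that contains $\Omega$. Since $\Gamma$ is a quasicircle, $R$ extends quasiconformally to the sphere \cite[Chapter 5]{Pom}, and is therefore quasisymmetric near the unit circle \cite[Chapter 3]{AIM}. Put
\begin{equation}\label{eq:collar}
\Psi_\Gamma(w)=R(e^{2\pi iw}).
\end{equation}
There is $t_0>0$, with $1/t_0$ an integer, such that $\Psi_\Gamma$ gives a chart on every disc $B(x,8t)$ with $x\in\R$ and $t\le t_0$, after rescaling. The parameters $\eta$ and $L$ depend only on $\Omega$. An eigenfunction is continuous on $\overline\Omega$, so it gives a solution in each of these charts.

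\begin{theorem}\label{thm:local}
Let $H$ be a complex polynomial and $h=\re H$. Let $\T\subset B_1^+$ be an open triangle with its base on the real axis, and let $B^+_{8\rho}\subset\T$. Assume that $\im H$ is strictly monotone on each side of $\T$, and increasing on the base. There exists $C=C(H,\T,\rho,\eta,L)$ such that, for every chart, every $k$-solution and every $s\ge0$,
\begin{equation}\label{eq:local}
\int_{B^+_{2\rho}}e^{-2sh}|\nabla U|^2\le e^{C(k+1)}\int_{B^+_{5\rho}\setminus B^+_{2\rho}}e^{-2sh}\big(|\nabla U|^2+U^2\big).
\end{equation}
\end{theorem}

The point is that the exponent is linear in $k$ and independent of $s$. The results are proved in the order
\[
\text{Theorem \ref{thm:local}}\ \Rightarrow\ \text{Theorem \ref{thm:tunnel}}\ \Rightarrow\ \text{Theorem \ref{thm:nodal}},
\]
where the last step uses Theorem \ref{thm:local} again at every scale.

\subsection{Strategy of the proof of Theorem \ref{thm:local}}

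\textbf{Notation and parameters.} Unless otherwise stated, $C$ and $c$ are positive constants depending only on $\eta$ and $L$. We write $a\approx b$ when $c\,a\le b\le Ca$. Two large parameters $\Lambda$ and $A$ are fixed, in this order, at the end of Section \ref{sec:step3}.

\begin{itemize}
\item \textbf{Step 1: A positive multiplier in a boundary cell.} In a cell of diameter at most $1/k$, the equation has a positive solution $\varphi$. The quotient $U/\varphi$ solves a divergence form equation, which can be reflected across the boundary. The Cauchy transform then turns its complex gradient into a holomorphic function.

\item \textbf{Step 2: Construction of the weight.} We solve
\[
\nabla\Phi\cdot\nabla\Theta=0,\qquad|\nabla\Theta|^2=|\nabla\Phi|^2+k^2,
\]
and prescribe on the boundary that $\Theta$ grows at rate at least $Ak$ with respect to arc length. This forces $|\nabla\Phi|\ge Ak/2$ everywhere. Since the boundary has finite length, $\Phi$ differs from $sh$ by $O(Ak)$ only.

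\item \textbf{Step 3: A Carleman estimate.} In each interior Whitney disc, $\Phi$ is a limiting weight for $\Delta+k^2$, and a logarithmic convexification gains a factor $1/\Lambda$. In each boundary cell, the flux of $\Phi$ gains a factor $e^{-cA}$. A Hardy inequality allows us to add these local estimates.
\end{itemize}

\textit{Comparison with \cite{LMNN25,LBS}.} Those papers work where the Poincar\'e constant is small enough for a positive multiplier to exist, and absorb holes of the size of the wavelength by a weight that varies enough across each of them. The reduction to a $\db$-equation by the Cauchy transform is taken from \cite{LBS}, and goes back to the similarity principle \cite{Vek}. Here the holes are replaced by the boundary cells. The main difference is Step 2. In \cite{LMNN25,LBS} the weight is explicit, and the logarithms come from a quasiconformal change of variable that depends on $u$. We let the weight solve the nonlinear equation exactly, so that no error accumulates across the scales between $1/k$ and $1$.

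\textit{Other ingredients.} The planar complex eikonal equation was studied by Magnanini and Talenti \cite{MT}. Limiting weights and their convexification come from \cite{KSU}. The argument excluding critical points is that of Rad\'o, in the form used in \cite{AM}. The summation of doubling indices along the boundary follows the pattern of \cite{LMNN21}.

\subsection{Organization of the paper}

Sections \ref{sec:step1}, \ref{sec:step2} and \ref{sec:step3} contain the three steps. Theorems \ref{thm:tunnel} and \ref{thm:nodal} are deduced in Section \ref{sec:global}. Section \ref{sec:final} lists some open questions. Three standard estimates are recalled in Appendix \ref{sec:app}.

\section{Step 1: A positive multiplier in a boundary cell}\label{sec:step1}

\subsection{Distortion estimates and the Cauchy transform}

By quasisymmetry, there is $\alpha\in(0,1)$ such that, whenever $B(w,t)\subset B(w',t')\subset B_8$,
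\begin{equation}\label{eq:qs}
c\Big(\frac t{t'}\Big)^{1/\alpha}\le\frac{r(w,t)}{r(w',t')}\le C\Big(\frac t{t'}\Big)^{\alpha},\qquad B\big(\Psi(w),c\,r(w,t)\big)\subset\Psi(B(w,t)).
\end{equation}
For $w\in B_4^+$ put $\varrho=y|\Psi'(w)|$. Koebe's theorems and \eqref{eq:qs} give
\begin{equation}\label{eq:koebe}
\varrho\approx r(x,y),\qquad|\Psi'(w)|\le Cy^{\alpha-1},\qquad B(\Psi(w),\varrho/8)\subset\Psi(B(w,y/2)).
\end{equation}
As a function of $z=\Psi(w)$, it satisfies
\begin{equation}\label{eq:rho}
\Delta\log\varrho=-\varrho^{-2},\qquad|\nabla^j\log\varrho|\le C\varrho^{-j}\quad(1\le j\le4).
\end{equation}

Let $\mathcal Cg(w)=\frac1\pi\int g(\zeta)(w-\zeta)^{-1}d\zeta$ be the Cauchy transform, so that $\db\,\mathcal Cg=g$. Suppose that $g$ is supported in $\overline{B_4}$ and $|g|\le|y|^{\alpha-1}$. Then $\int_{B(w,t)}|g|\le Ct^{1+\alpha}$ for every disc, and summing over dyadic annuli gives
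\begin{equation}\label{eq:cauchy}
\|\mathcal Cg\|_{C^\alpha(B_4)}\le C .
\end{equation}
If $g\in L^2$, then $\mathcal Cg\in H^1_{\rm loc}$. If $g(\bar w)=\overline{g(w)}$, then $\mathcal Cg$ is real on the real axis.

\subsection{Reduction to a holomorphic function}

Let $u$ be a $k$-solution with $k\le1$. The function $\varphi(z)=\cos(k\re z)$ solves $\Delta\varphi+k^2\varphi=0$, and on $\Psi(B_8)$ it satisfies
\begin{equation}\label{eq:phi}
1/2\le\varphi\le1,\qquad|\nabla_z\log\varphi|\le2k .
\end{equation}
We regard $\varphi$ as a function of $w\in B_4^+$ and extend it evenly in $y$. Set
\[
v=U/\varphi,\qquad F=\varphi\,\partial v=\partial U-U\,\partial\log\varphi .
\]

\begin{lemma}\label{lem:cell}
We have $F=e^\omega f$ in $B_4$, where $f$ is holomorphic, $\omega$ is continuous and $|\omega|\le Ck$. Moreover, if $x$ is real and $B(x,t)\subset B_4$, then
\begin{equation}\label{eq:Uf}
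c\,t\sup_{B(x,3t/4)}|f|\le\sup_{B(x,t)}|U|\le Ct\sup_{B(x,t)}|f| .
\end{equation}
\end{lemma}

\begin{proof}
Since $\int_{B_4^+}|\Psi'|^2<\infty$, the functions $\varphi^{\pm1}$ and $v$ belong to $H^1\cap L^\infty(B_4)$. By conformal invariance and odd reflection,
\begin{equation}\label{eq:div}
\nabla\cdot(\varphi^2\nabla v)=0\quad\text{in }B_4 .
\end{equation}
Thus $\re\db(\varphi F)=0$. Also $\im\db(F/\varphi)=0$, because $v$ is real. The product rule gives
\[
\db F=-(\partial\log\varphi)\overline F=\beta F,
\]
where $\beta=-(\partial\log\varphi)\overline F/F$, and $\beta=0$ where $F=0$.

By \eqref{eq:koebe} and \eqref{eq:phi}, $\beta\in L^2$ and $|\beta|\le Ck|y|^{\alpha-1}$. Hence $\omega=\mathcal C(\beta1_{B_4})$ lies in $H^1$, is continuous, and satisfies $|\omega|\le Ck$. Then $\db(e^{-\omega}F)=0$ in the sense of distributions, so $f=e^{-\omega}F$ is holomorphic.

In particular $v\in C^1$ and $|\nabla v|\approx|f|$. The upper bound in \eqref{eq:Uf} follows by integrating from the real axis. The lower bound follows from Caccioppoli's inequality for \eqref{eq:div} and the mean value inequality for $f$.
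\end{proof}

\section{Step 2: Construction of the weight}\label{sec:step2}

Let $H$ and $\T$ be as in Theorem \ref{thm:local}, and let $D=\Psi(\T)$. For a function $\psi$ without critical points, put $n=\nabla\psi/|\nabla\psi|$, $\tau=n^\perp$ and
\[
\M\psi=\Delta\psi+\frac{k^2}{|\nabla\psi|^2}\,\nabla^2\psi(\tau,\tau).
\]

\begin{prop}\label{prop:weight}
Let $A\ge2$, $\kappa\ge k$ and $s\ge0$. There exist real functions $\Phi,\Theta\in C^\infty(D)\cap C(\overline D)$ with the following properties, where $K=|\nabla\Phi|$, $\sigma=(1+k^2/K^2)^{1/2}$ and $G=\Phi+i\Theta$.
\begin{enumerate}
\item[(i)] $K\ge A\kappa/2$, $\ 1\le\sigma\le2$, $\ \nabla\cdot(\sigma\nabla\Phi)=0$, $\ \M\Phi=0$ and $|\db G|\le k$.
\item[(ii)] If $x<x'$ lie on the base of $\T$, then $\Theta(\Psi(x'))-\Theta(\Psi(x))\ge A\kappa\length\Psi([x,x'])$.
\item[(iii)] $|\Phi\circ\Psi-sh|\le C_\T A\kappa$ in $\T$, where $C_\T$ depends only on $\T,\eta,L$.
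\item[(iv)] If $B(z,8r)\subset D$, then on $B(z,r)$ we have $K\approx K(z)$ and $|\nabla^j\Phi|\le CK(z)r^{1-j}$ for $1\le j\le4$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: The boundary value problem.} The function $\im H$ attains its minimum and its maximum on $\partial\T$ at two vertices. It is strictly monotone on the two arcs joining them. By \eqref{eq:ca} and \eqref{eq:koebe}, the image under $\Psi$ of a segment $[w,w']\subset\partial\T$ has length at most $C_\T|w-w'|^\alpha$. By \eqref{eq:qs}, the images of the two arcs have length bounded below.

Let $\vartheta$ be the function on $\partial D$ that equals $0$ at the image of the first vertex, equals $\length\partial D$ at the image of the second, and is affine in arc length on both arcs. Its slope is at least $1$, and $\|\vartheta\circ\Psi\|_{C^\alpha(\partial\T)}\le C_\T$.

Choose a smooth nondecreasing $\gamma:[0,\infty)\to[1/2,1]$, constant near $0$, with $\gamma(t)=(1-t^{-2})^{1/2}$ for $t\ge2$. The field $a(\xi)=\gamma(|\xi|/k)\xi$ is the gradient of a convex function, and the eigenvalues of $Da$ lie in $[1/2,C]$. We solve
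\begin{equation}\label{eq:Theta}
\nabla\cdot a(\nabla\Theta)=0\ \text{ in }D,\qquad\Theta=s\im H\circ\Psi^{-1}+A\kappa\,\vartheta\ \text{ on }\partial D .
\end{equation}
For data that are restrictions of smooth functions, a solution exists by minimization. It also solves a linear uniformly elliptic equation, so it is continuous up to the boundary of the Jordan domain $D$ by \cite{LSW}. Uniform approximation of the data, the comparison principle and interior regularity \cite{GT} then give a solution $\Theta\in C^\infty(D)\cap C(\overline D)$. Property (ii) holds by construction.

\smallskip
\emph{Step 2: The lower bound on the gradient.} Let $|\xi|<A\kappa$ and $W(z)=\Theta(z)-\xi\cdot z$. This function solves a linear uniformly elliptic equation in divergence form, with smooth coefficients and no lower order terms. It is strictly monotone on each of the two boundary arcs.

Let $b$ lie strictly between the extreme values of $W$. By the maximum principle, the closure of each component of $\{W>b\}$ meets $\partial D\cap\{W>b\}$, which is a single arc. Since $W$ is continuous on $\overline D$, the set $D\cap\{W>b\}$ is connected. The same holds for $D\cap\{W<b\}$.

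At a critical point, the Hartman--Wintner theorem \cite{HW} would give at least four sectors on which $W-b$ has alternating signs, where $b$ is the critical value. This contradicts the connectedness of both sets, by the Jordan curve theorem. Therefore $\nabla\Theta\ne\xi$ in $D$. As $\xi$ is arbitrary,
\[
|\nabla\Theta|\ge A\kappa\ge2k\quad\text{in }D .
\]

Since $D$ is simply connected, \eqref{eq:Theta} allows us to define $\Phi$ by $\nabla\Phi=-i\,a(\nabla\Theta)$. Then $K^2=|\nabla\Theta|^2-k^2$ and $\nabla\Theta=i\sigma\nabla\Phi$. This gives the bounds on $K$ and $\sigma$, the equation $\nabla\cdot(\sigma\nabla\Phi)=0$, and $2|\db G|=(\sigma-1)K\le k$. Finally,
\[
\nabla\cdot(\sigma\nabla\Phi)=\sigma^{-1}\nabla^2\Phi(n,n)+\sigma\nabla^2\Phi(\tau,\tau)=\sigma^{-1}\M\Phi ,
\]
which proves (i).

\smallskip
\emph{Step 3: Comparison with $sh$.} Let $g=1_\T\,\db(G\circ\Psi)$, so that $|g|\le Ck\,y^{\alpha-1}$. The function $G\circ\Psi-sH-\mathcal Cg$ is holomorphic in $\T$. Its imaginary part is continuous on $\overline\T$, and by \eqref{eq:cauchy} its boundary values have $C^\alpha$ norm at most $C_\T A\kappa$. We transfer it to the unit disc by the Riemann map of $\T$, which is H\"older continuous. By Privalov's theorem on conjugate functions, the real part is continuous on $\overline\T$ and has oscillation at most $C_\T A\kappa$. Adding a constant to $\Phi$ gives (iii).

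\smallskip
\emph{Step 4: Interior estimates.} A level set of $\Theta$ in $D$ is a smooth curve without compact components, so each of its components separates $D$. By Step 2 with $\xi=0$, its complement has exactly two components. Hence the level set is a single arc, and $\Phi$ is strictly monotone along it. So $G$ is injective, and it is $2$-quasiconformal because $\sigma\le2$.

Let $B(z,8r)\subset D$ and $m=r^{-1}\osc_{B(z,4r)}\Theta$. The map $G$ is quasisymmetric on $B(z,4r)$ with an absolute distortion function \cite[Chapter 3]{AIM}. Thus $\osc_{B(z,r)}\Theta\ge c\,mr$, and $\sup_{B(z,r)}|\nabla\Theta|\ge c\,m$. The interior gradient estimate for \eqref{eq:Theta} gives $|\nabla\Theta|\le Cm$ on $B(z,3r)$.

The complex gradient $\partial\Theta$ is quasiregular \cite[Section 12.2]{GT} and has no zeros. Hence $\log|\nabla\Theta|$ solves a uniformly elliptic equation in divergence form. Harnack's inequality for $\log(Cm/|\nabla\Theta|)\ge0$ yields $|\nabla\Theta|\approx m$ on $B(z,2r)$.

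On the range $|\xi|\approx m$, $|\xi|\ge2k$, we have $|D^ja(\xi)|\le C_jm^{1-j}$. The interior $C^{1,\beta}$ estimate and Schauder's estimates, applied to $\Theta/(mr)$ on the rescaled disc, give (iv).
\end{proof}

\section{Step 3: The Carleman estimate}\label{sec:step3}

\subsection{An interior estimate}

\begin{lemma}\label{lem:carl}
Let $C_0,T\ge1$ and $k\le C_0T$. Let $\psi\in C^4(B_1)$ satisfy
\[
|\nabla\psi|\ge T/C_0,\qquad|\nabla^j\psi|\le C_0T\quad(1\le j\le4),\qquad\M\psi\ge\Lambda .
\]
If $\Lambda$ is large enough in terms of $C_0$, then every solution to $\Delta u+k^2u=0$ in $B_1$ satisfies
\[
\int_{B_{1/4}}e^{2\psi}\big(|\nabla u|^2+T^2u^2\big)\le\frac{C(C_0)}\Lambda\,T^2\int_{B_1}e^{2\psi}u^2 .
\]
\end{lemma}

\begin{proof}
In this proof, constants depend on $C_0$. Write $e^\psi(\Delta+k^2)e^{-\psi}=P_1+P_2$, with
\[
P_1=\Delta+|\nabla\psi|^2+k^2,\qquad P_2=-2\nabla\psi\cdot\nabla-\Delta\psi .
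\]
For real $v\in C_c^2(B_1)$, integration by parts gives
\[
2\langle P_1v,P_2v\rangle=\int4\nabla^2\psi(\nabla v,\nabla v)+\big(4\nabla^2\psi(\nabla\psi,\nabla\psi)-\Delta^2\psi\big)v^2 .
\]
Let $m=\nabla^2\psi(\tau,\tau)$, so that $|m|+|\Delta m|\le CT$. We have
\begin{gather*}
\big|\nabla^2\psi(\nabla v,\nabla v)-m|\nabla v|^2\big|\le CT|n\cdot\nabla v||\nabla v|\le C\big(|P_2v|+T|v|\big)|\nabla v|,\\
\int m|\nabla v|^2=\int m\big(|\nabla\psi|^2+k^2\big)v^2-\int m\,vP_1v+\frac12\int(\Delta m)v^2,\\
\|\nabla v\|^2\le CT^2\|v\|^2+\|P_1v\|\,\|v\| .
\end{gather*}
Moreover $m(|\nabla\psi|^2+k^2)+\nabla^2\psi(\nabla\psi,\nabla\psi)=|\nabla\psi|^2\M\psi$. By Young's inequality, all the remaining terms are bounded by $\|P_1v\|^2+\|P_2v\|^2+CT^2\|v\|^2$. Therefore
\[
\|(P_1+P_2)v\|^2\ge\int\big(4|\nabla\psi|^2\M\psi-CT^2\big)v^2\ge c\,\Lambda T^2\|v\|^2 .
\]
Take $v=\chi e^\psi u$, where $\chi=1$ on $B_{1/2}$ and $\chi$ is supported in $B_{3/4}$. With \eqref{eq:cacc}, we obtain
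\[
\Lambda T^2\int_{B_{1/2}}e^{2\psi}u^2\le C\int_{B_{3/4}}e^{2\psi}\big(|\nabla u|^2+u^2\big)\le CT^2\int_{B_1}e^{2\psi}u^2 .
\]
A second application of \eqref{eq:cacc} controls the gradient on $B_{1/4}$.
\end{proof}

\subsection{The covering and the convexified weight}

\textbf{Setting of parameters.} Let $\kappa=\max(k,k_0)$ and $\delta=c_0/\kappa$. The small constant $c_0$ and the large constant $k_0\ge1$ are fixed just below. Let $\Phi$ be given by Proposition \ref{prop:weight}, and set
\[
\psi=-\Phi-\Lambda\log\max(\varrho,\delta)\quad\text{in }D .
\]
By \eqref{eq:rho}, the gradient of the last term is at most $C\Lambda/\delta$. We assume $A\ge C\Lambda$, with $C$ so large that
\begin{equation}\label{eq:gradpsi}
|\nabla\psi+\nabla\Phi|\le K/2 .
\end{equation}
For $E\subset D$ we write
\[
\mathcal E(E)=\int_Ee^{2\psi}|\nabla u|^2dz,\qquad\mathcal E^*(E)=\int_Ee^{2\psi}\big(|\nabla u|^2+K^2u^2\big)dz .
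\]

\emph{Boundary cells.} For real $x$ with $|x|<2\rho$, choose $t(x)$ such that $r(x,t(x))=C_1\delta$. By \eqref{eq:qs} and \eqref{eq:koebe}, we can fix $C_1$ so large that every $w=x+iy\in B^+_{2\rho}$ with $\varrho\le4\delta$ lies in $B(x,t(x)/5)$. We then fix $c_0$ so small that $k\,r(x,8t(x))\le1$, and $k_0$ so large that $t(x)\le\rho/2$. Only $k_0$ depends on $\rho$.

Vitali's lemma provides points $x_i$, with $t_i=t(x_i)$, such that the discs $B(x_i,t_i/5)$ are disjoint and the sets
\[
Q_i=\Psi\big(x_i+B^+_{t_i}\big)
\]
cover $\Psi(B^+_{2\rho})\cap\{\varrho\le4\delta\}$. Put $Q_i^*=\Psi(x_i+B^+_{4t_i})$. These sets have diameter at most $C\delta$, and the images of the discs $B(x_i,t_i/5)$ contain disjoint discs of radius $c\delta$. Hence the $Q_i^*$ have bounded overlap.

\emph{Interior discs.} Fix $c_1\le1/64$ so small that $\varrho$ varies by a factor at most $2$ on each disc $B(z,c_1\varrho(z))$. By Vitali's lemma again, we cover $\Psi(B^+_{2\rho})\cap\{\varrho>4\delta\}$ by discs
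\[
Q_j=B(z_j,c_1\varrho(z_j)/4)
\]
centered in this set, such that the discs $Q_j^*=B(z_j,c_1\varrho(z_j))$ have bounded overlap.

All the sets $Q_i^*$ and $Q_j^*$ lie in $\Psi(B^+_{4\rho})$.

\subsection{The local gains}

\begin{lemma}\label{lem:int}
If $\Lambda$ and $A/\Lambda$ are large, every interior disc satisfies $\mathcal E(Q_j)\le C\Lambda^{-1}\mathcal E^*(Q_j^*)$.
\end{lemma}

\begin{proof}
On $Q_j^*$ we have $\psi=-\Phi-\Lambda\log\varrho$, and Proposition \ref{prop:weight} (iv) applies by \eqref{eq:koebe}. Write
\[
\M\psi=\tr\big(\mathbb A(\nabla\psi)\nabla^2\psi\big),\qquad\mathbb A(\xi)=I+k^2|\xi|^{-4}\,\xi^\perp\otimes\xi^\perp .
\]
The matrix $\mathbb A$ is even in $\xi$. For $|\xi|\ge K/2$ it satisfies $|\mathbb A-I|\le CA^{-2}$ and $|D\mathbb A|\le CA^{-2}/K$. Since $\M\Phi=0$, \eqref{eq:rho} and \eqref{eq:gradpsi} give
\begin{align*}
\M\psi&=\frac\Lambda{\varrho^2}-\Lambda\tr\big((\mathbb A(\nabla\psi)-I)\nabla^2\log\varrho\big)-\tr\big((\mathbb A(\nabla\psi)-\mathbb A(-\nabla\Phi))\nabla^2\Phi\big)\\
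&\ge\frac\Lambda{\varrho^2}\big(1-CA^{-2}\big)\ge\frac\Lambda{2\varrho^2}.
\end{align*}
Rescale $Q_j^*$ to the unit disc and let $T=c_1\varrho(z_j)K(z_j)$. Then $T\ge cA\ge\Lambda$. The hypotheses of Lemma \ref{lem:carl} hold with $c\Lambda$ in place of $\Lambda$, and with $C_0$ independent of $A$ and $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:bd}
Every boundary cell satisfies $\mathcal E(Q_i)\le C\big(e^{C\Lambda-cA}+A^{-2}\big)\mathcal E^*(Q_i^*)$.
\end{lemma}

\begin{proof}
Rescale the chart on $B(x_i,8t_i)$, so that $Q_i$ and $Q_i^*$ correspond to $B_1^+$ and $B_4^+$. The new wave number is at most $1$, so Lemma \ref{lem:cell} provides $F=e^\omega f$ in $B_4$. We regard $G$ and $\psi$ as functions of the new variable $w$.

Let $g=\db G$ in $B_4^+$, extended by $g(\bar w)=\overline{g(w)}$. Then $|g|\le C|y|^{\alpha-1}$, so $\mathcal Cg$ is bounded by $C$ and is real on the real axis. The function $G-\mathcal Cg$ is holomorphic in $B_4^+$ and continuous up to the axis, where its imaginary part is $\Theta$. Let $\Phi_0$ be the even extension of its real part. By the Cauchy--Riemann equations,
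\[
\int_{B_4}\Phi_0\,\Delta\chi=2\int_{-4}^4\Theta\,\partial_x\chi\,dx=-2\int_{-4}^4\chi\,d\Theta\qquad\forall\chi\in C_c^\infty(B_4).
\]
Hence $\log|f|-\Phi_0$ is subharmonic in $B_4$, and its Laplacian is at least the measure $2\,d\Theta$ carried by the axis. By Proposition \ref{prop:weight} (ii) and \eqref{eq:qs}, the $d\Theta$-mass of $[-1,1]$ is at least $cA\kappa\delta$, which is at least $cA$.

Let $w\in B_1$ and $5/2<t<3$. Jensen's formula shows that $\log|f(w)|-\Phi_0(w)$ is at most its mean over $\partial B(w,t)$, minus $cA$. We exponentiate and integrate in $t$ to get
\[
\sup_{B_1}|f|^2e^{-2\Phi_0}\le Ce^{-cA}\int_{B_4}|f|^2e^{-2\Phi_0}.
\]
On $Q_i^*$ we have $\max(\varrho,\delta)\approx\delta$, so $|\psi+\Phi_0+\Lambda\log\delta|\le C\Lambda$. Also $|f|\approx|F|$, and $|F|$ is even. Therefore
\[
\int_{B_1^+}e^{2\psi}|F|^2\le Ce^{C\Lambda-cA}\int_{B_4^+}e^{2\psi}|F|^2 .
\]
In the original physical variable, $4|F|^2dw=|\nabla u-u\nabla\log\varphi|^2dz$, and $|\nabla\log\varphi|\le2k\le4K/A$ by \eqref{eq:phi}. The lemma follows.
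\end{proof}

\subsection{End of the proof of Theorem \ref{thm:local}}

We first establish the Hardy inequality
\begin{equation}\label{eq:hardy}
\int_De^{2\psi}K^2g^2\le8\int_De^{2\psi}|\nabla g|^2\qquad\forall g\in H_0^1(D).
\end{equation}
For $g\in C_c^\infty(D)$, test $\nabla\cdot(\sigma\nabla\Phi)=0$ with $e^{2\psi}g^2$. By \eqref{eq:gradpsi}, we have $-\nabla\Phi\cdot\nabla\psi\ge K^2/2$, so
\[
\int\sigma e^{2\psi}K^2g^2\le2\int\sigma e^{2\psi}K|g||\nabla g| .
\]
As $1\le\sigma\le2$, this gives \eqref{eq:hardy}. The general case follows from Fatou's lemma, because $\psi$ is bounded.

Let $D_t=\Psi(B_t^+)$. Summing Lemmas \ref{lem:int} and \ref{lem:bd} over the covering, we obtain
\[
\mathcal E(D_{2\rho})\le\varepsilon\,\mathcal E^*(D_{4\rho}),\qquad\varepsilon=C\big(\Lambda^{-1}+e^{C\Lambda-cA}+A^{-2}\big).
\]
Apply \eqref{eq:hardy} to $g=(\chi U)\circ\Psi^{-1}$, where $\chi\in C_c^\infty(B_{5\rho})$ equals $1$ on $B_{4\rho}$ and $0\le\chi\le1$. This gives
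\[
\mathcal E^*(D_{4\rho})\le17\,\mathcal E(D_{5\rho})+C\rho^{-2}\int_{B^+_{5\rho}\setminus B^+_{4\rho}}e^{2\psi\circ\Psi}U^2dw .
\]

\textbf{Setting of parameters.} We fix $\Lambda$, and then $A$, so large that all the previous requirements hold and $17\varepsilon\le1/2$.

\smallskip
The term $\mathcal E(D_{2\rho})$ on the right-hand side can now be absorbed:
\[
\int_{B^+_{2\rho}}e^{2\psi\circ\Psi}|\nabla U|^2\le C\rho^{-2}\int_{B^+_{5\rho}\setminus B^+_{2\rho}}e^{2\psi\circ\Psi}\big(|\nabla U|^2+U^2\big).
\]
By Proposition \ref{prop:weight} (iii),
\[
|\psi\circ\Psi+sh|\le C_\T A\kappa+\Lambda(C+\log\kappa).
\]
Since $\kappa\le k+k_0$, we obtain \eqref{eq:local}. \qed

\section{From the local estimate to the nodal set}\label{sec:global}

\subsection{Subharmonic limits}

The next result says that when $|u|$ varies much faster than $e^{k}$, its logarithm behaves like a subharmonic function, also across the boundary. We use half-relaxed limits, as in the theory of viscosity solutions.

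\begin{prop}\label{prop:limit}
Let $u_n$ be $k_n$-solutions in charts $\Psi_n$, with $|U_n|\le1$ in $B_4$. Let $s_n/(k_n+1)\to\infty$ and $\ell_n=s_n^{-1}\log|U_n|$. Along a subsequence, there is an upper semicontinuous $\ell:B_4\to[-\infty,0]$ such that
\begin{equation}\label{eq:relax}
\limsup_n\max_E(\ell_n-h)\le\max_E(\ell-h),\qquad\liminf_n\sup_O\ell_n\ge\sup_O\ell
\end{equation}
for every compact set $E$, continuous function $h$ and open set $O$. The function $\ell$ is subharmonic or identically $-\infty$. The same holds for $s_n^{-1}\log|u_n|$ if $\Delta u_n+k_n^2u_n=0$ and $|u_n|\le1$ in a fixed disc.
\end{prop}

\begin{proof}
Extract a subsequence along which $\sup_B\ell_n$ converges in $[-\infty,0]$ for every rational disc $B$. Let $\ell(w)$ be the infimum of these limits over the rational discs containing $w$. Then $\ell$ is upper semicontinuous and satisfies \eqref{eq:relax}. If $\ell$ is neither subharmonic nor identically $-\infty$, there is a quadratic polynomial $p$ with $\Delta p<0$ such that $\ell-p$ has a finite strict local maximum. We normalize this maximum to be $0$ and exclude it.

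\smallskip
\emph{Interior points.} Consider first solutions in a fixed disc, and a maximum at $z_0$ with $\nabla p(z_0)\ne0$. On a small disc $B$ centered at $z_0$, the weight $\psi=-s_np$ satisfies $\M\psi\ge cs_n$ for large $n$, with $c$ depending on $p$. Lemma \ref{lem:carl} gives
\[
\int_{\frac14B}e^{-2s_np}u_n^2\le\int_{B\setminus\frac14B}e^{-2s_np}u_n^2 .
\]
By \eqref{eq:relax}, the right-hand side is at most $e^{-\theta s_n}$ for some $\theta>0$. By \eqref{eq:relax} and \eqref{eq:mean} on arbitrarily small discs around $z_0$, the left-hand side is at least $e^{-o(s_n)}$. This is a contradiction.

Suppose now that $\nabla p(z_0)=0$, and take $z_0=0$. Adding $\varepsilon|z|^2$ to $p$, we may assume that $\nabla^2p$ is invertible. For small $\xi$, the function $\ell-p(\cdot-\xi)$ attains its maximum over a fixed small disc at an interior point. We can make this maximum strict by adding a small quadratic term, so the previous case shows that it occurs at $\xi$. Hence $\ell(z)-\ell(\xi)\le C|z-\xi|^2$ for all small $z$ and $\xi$, and $\ell$ is constant near $0$. Then $p$ has a local minimum, which contradicts $\Delta p<0$.

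For solutions in charts, \eqref{eq:qs} allows us to assume that $\Psi_n$ converges locally uniformly to a map that is conformal in $B_8^+$. By conformal invariance and evenness, $\ell$ is then subharmonic or identically $-\infty$ in each open half-disc.

\smallskip
\emph{Boundary points.} The maximum of $\ell-p$ is therefore on the real axis. Since $\ell$ is even in $y$, we may replace $p$ by its even part. For small $\varepsilon>0$, maximize $\ell-p+\varepsilon y$ over a small closed upper half-disc. The maximum is attained away from the circular boundary, and it lies on the axis by the interior case.

After rescaling the charts at that point, we have a polynomial $q$ with $q_y(0)<0$, $q(0)=\ell(0)$, and $\ell\le q$ near $0$ in $\{y\ge0\}$. Put
\[
h=q(0)+q_x(0)x+\tfrac12q_y(0)y+C_2(x^2-y^2).
\]
If $C_2$ is large, then $h>q$ in a punctured neighbourhood of $0$ in $\{y\ge0\}$. We have $h=\re H$ for a polynomial $H$, and $\partial_x\im H(0)=-h_y(0)>0$.

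Choose a triangle with base $[-1,1]$ such that $w\mapsto\im(H'(0)w)$ is constant on none of its sides. A small dilate $\T$ of this triangle satisfies the hypotheses of Theorem \ref{thm:local}, for a suitably small $\rho$.

By \eqref{eq:relax}, there is $\theta>0$ such that $|U_n|e^{-s_nh}\le e^{-\theta s_n}$ on $B^+_{6\rho}\setminus B^+_\rho$ for large $n$. Use \eqref{eq:local} with $s=s_n$, together with \eqref{eq:cacc} and $\int_{B_4^+}|\Psi_n'|^2\le C$. We get
\begin{equation}\label{eq:small}
\int_{B^+_{2\rho}}e^{-2s_nh}|\nabla U_n|^2\le e^{-2\theta s_n+o(s_n)} .
\end{equation}
On the other hand, fix $t<\rho$. By \eqref{eq:mean}, \eqref{eq:qs}, the bound $|\Psi_n'|\le C/y$ and the one-dimensional Hardy inequality,
\[
\sup_{B_{t/2}}U_n^2\le C_t(k_n+1)^2\int_{B_t^+}U_n^2|\Psi_n'|^2\le C_t(k_n+1)^2\int_{B_t^+}|\nabla U_n|^2 .
\]
By \eqref{eq:relax} and $\ell(0)=h(0)$, the left-hand side of \eqref{eq:small} is thus at least $e^{-C_hts_n-o(s_n)}$. This is a contradiction for small $t$.
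\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tunnel}]
Suppose the theorem fails. Then there are eigenfunctions $u_n$ with $\sup_\Omega|u_n|=1$ and $\sup_B|u_n|=e^{-s_n}$, where $s_n/\sqrt{\lambda_n}\to\infty$. Since the eigenvalues are bounded below, $s_n/(\sqrt{\lambda_n}+1)\to\infty$.

Define the limit $\ell$ of $s_n^{-1}\log|u_n|$ on $\overline\Omega$ as above. Then $\max_{\overline\Omega}\ell=0$ and $\ell\le-1$ on $B$. The set $\{\ell=0\}$ is closed. It is also open in $\overline\Omega$, by Proposition \ref{prop:limit} and the strong maximum principle, applied in interior discs and in the charts \eqref{eq:collar}. Hence $\ell\equiv0$, a contradiction.
\end{proof}

\subsection{Doubling indices along the boundary}

For a real interval $I$ with center $x_I$, put $B_I=B(x_I,|I|)$ and
\[
r(I)=r(x_I,8|I|),\qquad N(I)=\log\frac{\sup_{4B_I}|U|}{\sup_{B_I}|U|}.
\]
Let $I_0=[-1/2,1/2]$. We denote by $\mathcal P_m(I)$ the partition of $I$ into $m$ intervals of equal length.

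\begin{lemma}\label{lem:sub}
Let $\ell\le0$ be subharmonic in $B_3$, with $\max_{\overline{B_1}}\ell\ge-N$. For every $m\ge8$,
\[
\sum_{J\in\mathcal P_m(I_0)}\Big(\max_{4\overline{B_J}}\ell-\sup_{\frac12B_J}\ell\Big)\le CN\log m .
\]
\end{lemma}

\begin{proof}
The Riesz representation in $B_{5/2}$ and Harnack's inequality give
\[
\ell(w)=\int_{B_2}\log|w-\zeta|\,d\mu(\zeta)+h_0(w),
\]
where $\mu\ge0$, $\mu(B_2)\le CN$, and $h_0$ is harmonic with $|\nabla h_0|\le CN$ in $B_{3/2}$. Let $t=1/m$. We bound $\sup_{\frac12B_J}\ell$ from below by the mean of $\ell$ over $\partial B(x_J,t/4)$. The term indexed by $J$ is then at most
\[
CNt+\int\log\frac{|x_J-\zeta|+4t}{\max(|x_J-\zeta|,t/4)}\,d\mu(\zeta)\le CNt+C\int\frac t{t+|x_J-\zeta|}\,d\mu(\zeta).
\]
The sum over $J$ of the last integrand is at most $C\log m$.
\end{proof}

\begin{prop}\label{prop:doubling}
There is an absolute constant $C_*$ such that every $k$-solution satisfies, for every integer $M\ge8$ and every disc $B'\subset B_4$,
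\begin{align}
\sum_{J\in\mathcal P_M(I_0)}N(J)&\le C_*(\log M)\,N(I_0)+C_M(k+1),\label{eq:children}\\
\log\frac{\sup_{B_4}|U|}{\sup_{B'}|U|}&\le C_{B'}\big(N(I_0)+k+1\big).\label{eq:three}
\end{align}
The constants $C_M$ and $C_{B'}$ also depend on $\eta$ and $L$.
\end{prop}

\begin{proof}
Normalize $\sup_{B_4}|U|=1$, and let $C_*$ exceed the constant of Lemma \ref{lem:sub}. Suppose that \eqref{eq:children} fails with $C_M=n$ for a solution $u_n$. Set
\[
s_n=\frac1{C_*\log M}\sum_JN_n(J).
\]
Then $s_n\ge N_n(I_0)$ and $s_n/(k_n+1)\to\infty$. The limit $\ell$ of Proposition \ref{prop:limit} satisfies $\max_{\overline{B_1}}\ell\ge-1$. By \eqref{eq:relax} and Lemma \ref{lem:sub}, we get $\limsup s_n^{-1}\sum_JN_n(J)<C_*\log M$, which contradicts the choice of $s_n$.

If \eqref{eq:three} fails along a sequence, take for $s_n$ its left-hand side. The limit satisfies $\max_{\overline{B_1}}\ell=0$, so $\ell\equiv0$. But $\ell\le-1$ on $B'$, a contradiction.
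\end{proof}

\textbf{Setting of parameters.} By \eqref{eq:qs}, we can fix $M\ge8$ so large that
\begin{equation}\label{eq:M}
C_*(\log M)\,r(J)\le\tfrac12r(I)\qquad\forall J\in\mathcal P_M(I).
\end{equation}
From now on, constants may depend on $M$.

\subsection{The nodal set in boxes}

For an interval $I$, define
\[
W_I=I\times\big[|I|/M,|I|\big],\qquad\widehat I=I\times\big(0,|I|\big].
\]

\begin{lemma}\label{lem:whitney}
Every $k$-solution satisfies
\[
\Hh^1\big(Z_u\cap\Psi(W_I)\big)\le Cr(I)\big(N(I)+k\,r(I)+1\big)\quad\text{whenever }8B_I\subset B_8 .
\]
\end{lemma}

\begin{proof}
By rescaling, we may take $I=I_0$. By \eqref{eq:koebe} and Koebe's distortion theorem, $W_{I_0}$ is covered by a fixed finite family of discs $B'$ with the following property: $\Psi(B')$ lies in a disc $B(z,r)$ with $B(z,8r)\subset\Psi(B_4^+)$. Apply \eqref{eq:DF} in $B(z,r)$, and then \eqref{eq:three}.
\end{proof}

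\begin{lemma}\label{lem:subwave}
There is $c_*\in(0,1)$ such that, if $8B_I\subset B_8$ and $k\,r(I)\le c_*$, then
\[
\Hh^1\big(Z_u\cap\Psi(\widehat I\,)\big)\le Cr(I)\big(N(I)+1\big).
\]
\end{lemma}

\begin{proof}
Take $I=I_0$, and let $F=e^\omega f$ be given by Lemma \ref{lem:cell}. The box $\widehat{I_0}$ is the union of $W_{I_0}$ and of the boxes $W_J$ with $J\in\mathcal P_{M^j}(I_0)$, $j\ge1$. The first one is handled by Lemma \ref{lem:whitney}. For the others, put
\[
n(J)=\log\frac{\sup_{4B_J}|f|}{\sup_{\frac12B_J}|f|}.
\]
By \eqref{eq:Uf}, we have $N(J)\le n(J)+C$ and $\log(\sup_{B_3}|f|/\sup_{B_1}|f|)\le N(I_0)+C$. Lemma \ref{lem:sub}, applied to $\log(|f|/\sup_{B_3}|f|)$, gives
\begin{equation}\label{eq:nJ}
\sum_{J\in\mathcal P_{M^j}(I_0)}n(J)\le Cj\big(N(I_0)+1\big).
\end{equation}

Suppose that $n(J)\le c_2$, with $c_2$ small. By the Schwarz--Pick lemma, $f/f(x_J)$ is uniformly close to $1$ on $2B_J$. If $c_*$ is small, so is $\omega$, and therefore
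\[
|F-F(x_J)|<|F(x_J)|\quad\text{on }2B_J .
\]
Since $v$ vanishes on the axis, $F(x_J)$ is purely imaginary. Thus $\im F=-\varphi\,\partial_yv/2$ has no zero in $2B_J$, and $U$ has no zero in $W_J$.

If $n(J)>c_2$, Lemma \ref{lem:whitney} gives $\Hh^1(Z_u\cap\Psi(W_J))\le Cr(J)\,n(J)$. So this bound holds for every $J$. As $r(J)\le CM^{-j\alpha}$, we conclude by summing \eqref{eq:nJ} over $j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nodal}}

Let $k=\sqrt\lambda$, which is bounded below. Constants now depend on $\Omega$. The part of $\Omega$ outside the collars $\Psi_\Gamma(\{0<y<t_0\})$ is compact. Cover it by finitely many small discs. By \eqref{eq:DF} and Theorem \ref{thm:tunnel}, the nodal set has length at most $Ck$ there.

Fix a boundary component $\Gamma$, and define $r(I)$ and $N(I)$ using $\Psi_\Gamma$. We build a family $\mathcal I$ of intervals. Start from the \emph{top} intervals, those of $\mathcal P_{1/t_0}([0,1])$. If $I\in\mathcal I$ and $k\,r(I)>c_*$, add to $\mathcal I$ the intervals of $\mathcal P_M(I)$. Otherwise call $I$ \emph{terminal}. The family is finite by \eqref{eq:qs}.

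The strip $[0,1]\times(0,t_0]$ is covered by the boxes $W_I$ with $I$ non-terminal and the boxes $\widehat I$ with $I$ terminal. By Lemmas \ref{lem:whitney} and \ref{lem:subwave}, the length of the nodal set in the collar is at most
\begin{equation}\label{eq:total}
C\sum_{I\in\mathcal I}r(I)\big(N(I)+k\,r(I)+1\big).
\end{equation}

The sets $\Psi_\Gamma(W_I)\subset\Omega$ have disjoint interiors, and each contains a disc of radius $c\,r(I)$. Hence $\sum_{\mathcal I}r(I)^2\le C$. If $J$ has parent $I$, then $r(J)\le r(I)\le k\,r(I)^2/c_*$. Hence $\sum_{\mathcal I}r(I)\le Ck$.

It remains to bound $S=\sum_{\mathcal I}r(I)N(I)$. For a top interval, $N(I)\le Ck$ by Theorem \ref{thm:tunnel}. For a non-terminal interval, \eqref{eq:children} in the rescaled chart and \eqref{eq:M} give
\[
\sum_{J\in\mathcal P_M(I)}r(J)N(J)\le\tfrac12r(I)N(I)+Ck\,r(I)^2 .
\]
Summing over $I$, we obtain $S\le\frac12S+Ck$. Therefore \eqref{eq:total} is at most $Ck$. Adding the finitely many collars ends the proof. \qed

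\section{Final comments}\label{sec:final}

\begin{enumerate}
\item The constants in Theorems \ref{thm:nodal} and \ref{thm:tunnel} come from a compactness argument and are not explicit. It would be interesting to know whether the constant in Theorem \ref{thm:nodal} can be bounded in terms of the area, the perimeter and the connectivity alone.

\item Rectifiability enters through the boundary datum $\vartheta$ in \eqref{eq:Theta}. We do not know whether Theorem \ref{thm:nodal} holds for fractal quasidiscs.

\item The weight of Proposition \ref{prop:weight} does not depend on $u$ or on its boundary condition. This suggests that the Neumann problem can be treated in a similar way. We have not done so here.

\item Conformal charts, the similarity principle and the absence of critical points are specific to the plane. Our argument says nothing about \eqref{eq:yau} for general Lipschitz domains when $n\ge3$.
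\end{enumerate}

\appendix
\section{Standard estimates for the Helmholtz equation}\label{sec:app}

Let $u$ be a real solution to $\Delta u+k^2u=0$. In the first two estimates, $u$ may be defined on one side of a Dirichlet boundary, and is then extended by zero. All constants are absolute.

\emph{Caccioppoli's inequality.} For Lipschitz functions $\chi$ and $\psi$, with $\chi$ compactly supported, testing with $\chi^2e^{2\psi}u$ gives
\begin{equation}\label{eq:cacc}
\int\chi^2e^{2\psi}|\nabla u|^2\le C\int e^{2\psi}\big(|\nabla\chi|^2+\chi^2|\nabla\psi|^2+k^2\chi^2\big)u^2 .
\end{equation}
The same holds for $U$ in a chart, with $k^2|\Psi'|^2$ in place of $k^2$.

\emph{Mean value inequality.} Since $\Delta|u|\ge-k^2|u|$, the local bound for subsolutions \cite[Theorem 8.17]{GT} at scale $\min(r,1/k)$ gives
\begin{equation}\label{eq:mean}
|u(z)|\le C\big(k+r^{-1}\big)\|u\|_{L^2(B(z,r))} .
\end{equation}

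\emph{Interior nodal length.} By \cite{DF88,Lin}, a harmonic function $g\not\equiv0$ in a ball $4B\subset\R^3$, where $B$ has radius $R$, satisfies
\[
\Hh^2(\{g=0\}\cap B)\le CR^2\Big(1+\log\frac{\sup_{4B}|g|}{\sup_B|g|}\Big).
\]
Take $g(z,t)=u(z)e^{kt}$ and $R=2r$. If $u\not\equiv0$ solves the equation in $B(z,8r)$, we obtain
\begin{equation}\label{eq:DF}
\Hh^1\big(Z_u\cap B(z,r)\big)\le Cr\Big(1+kr+\log\frac{\sup_{B(z,8r)}|u|}{\sup_{B(z,r)}|u|}\Big).
\end{equation}

\end{document}
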